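\documentclass[a4paper,english,fontsize=10pt,parskip=half,abstracton]{scrartcl}
\usepackage{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,left=20mm,right=20mm,top=30mm,bottom=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\C}{\operatorname{C}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\Z}{\operatorname{Z}}
\newcommand{\pcore}{\operatorname{O}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\GU}{\operatorname{GU}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\PGL}{\operatorname{PGL}}
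\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PSU}{\operatorname{PSU}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bT}{\mathbf{T}}

\title{On blocks containing a simple module with small vertex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing
\maketitle
\begin{abstract}\noindent
Using the classification of finite simple groups, we bound the defect of a $p$-block in terms of the vertex of one simple module and of certain simple sections of the group. For $p\ne 3,5$ this determines the section-closed classes of finite groups with the vertex-bounded-defect property.
\end{abstract}

In \cite{DM}, Danz and M\"uller studied the \emph{vertex-bounded-defect property}. A class $\mathcal{G}$ of finite groups has this property with respect to a $p$-group $Q$ if there is a bound for the defects of those $p$-blocks of groups in $\mathcal{G}$ which contain a simple module with vertex isomorphic to $Q$. It is the property needed to pass from Puig's finiteness conjecture for source algebras to Feit's conjecture on sources of simple modules \cite[Theorem~3.8]{DM}. By work of Erdmann, it always holds when $Q$ is cyclic \cite{ErCyclic}, and it fails for the Klein four group and the groups $\PSL_2(q)$ \cite{ErDihedral}. Puig asked whether it always holds for odd $p$ (cf. \cite[Question~3.4]{DM}). Zhang \cite{Zhang} reduced this question to quasisimple groups, and the property was verified in \cite{DM} for the symmetric groups and several related families.

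The general problem of deciding which classes of groups have the property was raised in \cite[Section~3]{DM}. We solve it here for classes closed under taking sections, provided $p\ne 3,5$, and we prove a bound which is valid for all finite groups and all primes.

Throughout, $(\mathbb{K},\mathcal{O},k)$ is a large enough $p$-modular system with $k$ algebraically closed, $q$ is a prime power coprime to $p$, and $|x|_p$ is the $p$-part of an integer $x$. The nonabelian simple groups in the following table are called \emph{critical}.
\[
\begin{array}{l|l|l}
\text{prime}&\text{critical group}&\text{level}\\\hline
\text{any }p&\PSL_p(q)&|q-1|_p\\
p=2&\PSL_3(q)&|q+1|_2\\
p=3&G_2(q),\ {}^2F_4(q)\quad(q>2)&|q^2-1|_3\\
p=5&E_8(q)&|q^4-1|_5
\end{array}
\]
Let $m_p(G)$ be the largest level of a critical group involved in $G$, with $m_p(G)=1$ if there is none. Given a positive integer $m$, we call a nonabelian simple group $X$ \emph{$m$-large} if one of the following holds:
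\begin{enumerate}[(a)]
\item $p$ is odd, $X\cong\PSL_n(q)$, $p\mid n$ and $|q-1|_p>m$;
\item $p$ is odd, $X\cong\PSU_n(q)$, $p\mid n$, $n>p$ and $|q+1|_p>m$;
\item $p=3$, $X$ is of exceptional Lie type over $\mathbb{F}_q$ but not a Suzuki group, $q>2$ and $|q^2-1|_3>m$;
\item $p=5$, $X\cong E_8(q)$ and $|q^4-1|_5>m$;
\item $p=2$, $X$ is of Lie type in odd characteristic and $m_2(X)>m$.
\end{enumerate}
In each case $m_p(X)>m$. For (b) this follows from $\SL_p(q^2)\le\SU_{2p}(q)$, and the groups in (c) other than ${}^2F_4(q)$ involve $G_2(q)$. We prove:

\begin{Theorem}\label{main}
There is an absolute constant $c$ with the following property. Let $B$ be a $p$-block of a finite group $G$ with defect group $D$, and let $Q$ be a vertex of a simple $B$-module. Then
\begin{equation}\label{bound}
|D|\le\bigl(2\,m_p(G)\bigr)^{|Q|^c}.
\end{equation}
More precisely, suppose that $|D|>(2m)^{|Q|^c}$ for a positive integer $m$. Then $B$ is Morita equivalent to a block, with defect group isomorphic to $D$, of a finite group $H$ having a component $L$ such that $L/\Z(L)$ is $m$-large and involved in $G$. If $B$ is the principal block, one can take $H=G/\pcore_{p'}(G)$.
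\end{Theorem}

The examples in Proposition~\ref{examples}, which extend those of Erdmann, show that a hypothesis on $G$ is needed for every prime. They are included to establish sharpness; the point of Theorem~\ref{main} is that there are no further obstructions. The two results together give the following criterion.

\begin{Corollary}\label{criterion}
Let $p\notin\{3,5\}$, and let $\mathcal{G}$ be a class of finite groups which is closed under taking sections. Then the following are equivalent:
\begin{enumerate}[(i)]
\item $\mathcal{G}$ has the vertex-bounded-defect property with respect to every $p$-group;
\item $\mathcal{G}$ has the vertex-bounded-defect property with respect to $C_p\times C_p$;
\item $|q-1|_p$ is bounded for the groups $\PSL_p(q)$ in $\mathcal{G}$ and, if $p=2$, also $|q+1|_2$ is bounded for the groups $\PSL_3(q)$ in $\mathcal{G}$.
\end{enumerate}
\end{Corollary}

For $p\in\{3,5\}$, Theorem~\ref{main} still gives (i) when all critical groups in $\mathcal{G}$ have bounded level. We do not decide whether the last two rows of the table are really needed.

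Taking $m=1$ in Theorem~\ref{main} and in Proposition~\ref{quasisimple} below, we obtain a bound of the kind Puig asked for.

\begin{Corollary}\label{puig}
In the notation of Theorem~\ref{main}, we have $|D|\le 2^{|Q|^c}$ in each of the following cases:
\begin{enumerate}[(i)]
\item $p\ge7$, and $G$ involves no group $\PSL_p(q)$ with $p\mid q-1$;
\item $B$ is the principal block, and no composition factor of $G$ is $1$-large;
\item $G$ is quasisimple, and $G/\Z(G)$ is not $1$-large.
\end{enumerate}
\end{Corollary}

For odd $p$, part (iii) covers all quasisimple symplectic and orthogonal groups. For arbitrary blocks, sections cannot be replaced by composition factors. Indeed, any $X\le A_n$ is the stabilizer of a linear character of the regular module $V=\mathbb{F}_rA_n$, where $r\ne p$ is a prime. Hence the defect groups and vertices which occur for $X$ also occur for $V\rtimes A_n$.

The proof follows the method of Eaton, K\"ulshammer and Sambale \cite{EKS}. Nilpotent blocks of normal subgroups are removed by the theorem of K\"ulshammer and Puig. This leaves a group governed by its components, and these are examined by means of the classification. The reduction is related to that of \cite{Zhang}; we give it in full since we have to keep track of the sections and of the size of the bound.

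We begin with some known facts. For class functions $\alpha,\beta$ we write $\langle\alpha,\beta\rangle'$ for the usual inner product with the sum restricted to the $p$-regular elements. A $p$-subgroup $R\le G$ is \emph{radical} if $R=\pcore_p(\N_G(R))$.

\begin{Lemma}\label{facts}
Let $S$ be a simple $kG$-module with vertex $Q$ and Brauer character $\varphi$, lying in a block $B$.
\begin{enumerate}[(i)]
\item $B$ has a defect group $D$ with $\C_D(Q)\le Q\le D$. In particular $\Z(D)\le Q$, and $Q=D$ if $D$ is abelian.
\item $\pcore_p(G)\le Q$, $D$ is radical, and $\pcore_p(\Z(\C_G(z)))\le\Z(D)$ for all $z\in\Z(D)$.
\item For $H\le G$, the indecomposable summands of $S_H$ have vertices of order at most $|Q|$.
\item $|Q|\langle\psi,\varphi\rangle'\in\mathcal{O}$ for every generalized character $\psi$ of $G$.
\item If $B$ covers a $G$-stable block $b$ of $N\unlhd G$, then $D\cap N$ is a defect group of $b$.
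\item $B$ has at most $|D|^2$ simple modules.
\item If $G=\widehat{G}/Z$ with $Z\le\Z(\widehat{G})$, then the inflation of $S$ has a vertex of order $|Q||Z|_p$, and its block has a defect group $\widehat{D}$ with $\widehat{D}/\pcore_p(Z)\cong D$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (i) is Kn\"orr's theorem \cite{Knorr}, and (vi) follows from the Brauer--Feit bound. Parts (iii), (v), (vii) and the first two claims of (ii) are standard (cf. \cite{NT}). For the last claim of (ii), note that $\pcore_p(\Z(\C_G(z)))$ centralizes $D\C_G(D)$. So it lies in $\pcore_p(\Z(\C_G(D)))\le\pcore_p(\N_G(D))=D$.

For (iv), let $x$ be $p$-regular and let $P$ be a Sylow $p$-subgroup of $\C_G(x)$. Each eigenspace $U$ of $x$ on $S$ is a summand of $S_P$. By (iii) and Green's theorem on dimensions, $|P|$ divides $|Q|\dim U$. Thus $|Q|\varphi(x)/\lvert\C_G(x)\rvert\in\mathcal{O}$, and we sum over the $p$-regular classes.
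\end{proof}

From now on $D$ is chosen as in Lemma~\ref{facts}(i). The next lemma shows that it is enough to control the exponent of $D$.

\begin{Lemma}\label{rank}
Let $Q\le D$ be $p$-groups with $\C_D(Q)\le Q$, and let $v=|Q|$. Then every section of $D$ can be generated by $3v^4$ elements, and $|D|\le\exp(D)^{2v^4}$.
\end{Lemma}

\begin{proof}
Let $A$ be a maximal abelian normal subgroup of $D$, and let $r$ be its rank. The socle of the $\mathbb{F}_pQ$-module $\Omega_1(A)$ lies in $\C_D(Q)\le Q$, so it has dimension at most $v$. Hence $\Omega_1(A)$ embeds into $(\mathbb{F}_pQ)^v$, and $r\le v^2$. Since $\C_D(A)=A$, the group $D/A$ embeds into $\Aut(A)$. Every $p$-subgroup of $\Aut(A)$ can be generated by $r(5r-1)/2$ elements \cite[Lemma~5]{Roseblade}. This gives the first claim. The second follows from $|A|\le\exp(D)^r$ and $\lvert\Aut(A)\rvert\le|A|^r$.
\end{proof}

Outer automorphisms of the components will be handled as follows.

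\begin{Lemma}\label{pstep}
Let $N\unlhd H$ be such that $H/N$ is a $p$-group. Let $S$ be a simple $kH$-module with vertex $Q$ whose block covers an $H$-stable block of $N$ with defect group $R$. Then $|H:N|\le|R|^2|Q|$.
\end{Lemma}

\begin{proof}
Let $T$ be a simple summand of $S_N$, with inertia group $I$. Then $|H:I|\le|R|^2$ by Lemma~\ref{facts}(vi). The Clifford correspondent $T'$ of $S$ is a summand of $S_I$, so it has a vertex $Q'$ with $|Q'|\le|Q|$. As $I/N$ is a $p$-group, we have $T'_N\cong T$. By Green's indecomposability theorem, $T'$ is induced from $Q'N$. Since $T'_N$ is indecomposable, this forces $I=Q'N$. Hence $|I:N|\le|Q|$.
\end{proof}

We also need two results on classical groups. As usual, $\GL^+=\GL$ and $\GL^-=\GU$, and similarly for $\SL^\pm$ and $\PSL^\pm$.

\begin{Lemma}\label{radical}
Let $p$ be odd, and let $I$ be $\GL_n^\pm(q)$ or the isometry group of a nondegenerate symplectic or quadratic space over $\mathbb{F}_q$. Let $P\ne1$ be a direct factor of a radical $p$-subgroup $R$ of $I$. If the abelian subgroups of $P$ have rank at most $\rho$, then $\exp(P)\le p\rho\lvert\Z(P)\rvert$.
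\end{Lemma}

\begin{proof}
Call a $p$-group \emph{basic} if it has the form $E\wr Y$, where $\Z(E)$ is cyclic and nontrivial, $E/\Z(E)$ is elementary abelian, and $Y$ is a transitive permutation group. If $I=\GL_n^\pm(q)$, then $R$ is a direct product of basic groups, by \cite[Section~4]{AF} and \cite[Section~2]{An}.

The same holds in the other cases. To see this, let $V$ be the natural module, $V_0=\C_V(\Z(R))$ and $C=\C_I(\Z(R))$. As $p$ is odd, $C$ is the direct product of the isometry group of $V_0$ and of general linear and unitary groups over extensions of $\mathbb{F}_q$. Since $\N_C(R)\unlhd\N_I(R)$, the group $R$ is radical in $C$. So it is a direct product of radical subgroups of the factors of $C$. The one belonging to $V_0$ is trivial, because its center lies in $\Z(R)$ and therefore acts trivially on $V_0$.

A basic group has cyclic center $\Z(E\wr Y)\cong\Z(E)$, so it is directly indecomposable. By the Krull--Schmidt theorem, $P$ is a direct product of basic groups as well. Let $E\wr Y$ be one of them, with $Y$ of degree $d$. It contains $\Z(E)^d$, so $d\le\rho$. Thus $\exp(E\wr Y)\le d\exp(E)\le\rho\,p\lvert\Z(E)\rvert\le p\rho\lvert\Z(P)\rvert$.
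\end{proof}

The groups $\PSL_p(q)$ with $p\mid q-1$ and $\PSU_p(q')$ with $p\mid q'+1$ have the same Sylow $p$-subgroups when $|q-1|_p=|q'+1|_p$, so Kn\"orr's theorem cannot tell them apart. The following lemma explains why only the linear groups are critical. Its last step uses a positivity theorem of Bonnaf\'e and Rouquier in the manner of Dudas \cite{Dudas} and Dudas--Malle \cite{DudasMalle}.

\begin{Lemma}\label{unitary}
Let $p$ be any prime, $G=\SU_p(q)$ and $p^a=|q+1|_p$. Let $S$ be a simple $kG$-module with vertex $Q$, lying in a block with nonabelian defect groups. Then $|Q|\ge p^{a-1}$.
\end{Lemma}

\begin{proof}
Suppose that $|Q|\le p^{a-2}$. Let $\widetilde{G}=\GU_p(q)$, and let $\varphi$ be an irreducible Brauer character of $\widetilde{G}$ lying over $S$. Its block has nonabelian defect groups. It is contained in a union of blocks $\mathcal{E}_p(\widetilde{G},s)$, where $s$ is a semisimple $p'$-element, and its defect groups embed into $\C_{\widetilde{G}}(s)$ (cf. \cite{FS,Broue}). If $s$ is not central, then $\C_{\widetilde{G}}(s)$ is a product of general linear and unitary groups of degree less than $p$, and these have abelian Sylow $p$-subgroups. So $s$ is central. After multiplying $\varphi$ by a linear character, we may assume that $s=1$. Let $\mathcal{I}$ be the set of irreducible Brauer characters in $\mathcal{E}_p(\widetilde{G},1)$. For $\eta\in\mathcal{I}$, let $\Phi_\eta$ be the corresponding projective indecomposable character.

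We use basic Deligne--Lusztig theory, as in \cite{DigneMichel}. For a partition $\mu$ of $p$, let $T_\mu$ be a maximal torus of $\widetilde{G}$ of type $\mu$, of order $\prod_i(q^{\mu_i}-(-1)^{\mu_i})$. Let $z_\mu$ be the order of the centralizer in $S_p$ of an element of cycle type $\mu$. Put
\[
R_\mu=R_{T_\mu}^{\widetilde{G}}(1),\qquad\Psi_\mu=\sum_{\theta\in\Irr(T_\mu)}R_{T_\mu}^{\widetilde{G}}(\theta).
\]
Then $\Psi_\mu$ is a virtual projective character. By the character formula, the $R_{T_\mu}^{\widetilde{G}}(\theta)$ with $\theta$ of $p$-power order agree with $R_\mu$ on $p$-regular elements, and their average vanishes on $p$-singular elements. So the orthogonality relations give
\begin{equation}\label{orth}
\langle\Psi_\mu,R_\nu\rangle'=\delta_{\mu\nu}z_\mu,\qquad\langle R_\mu,R_\nu\rangle'=\delta_{\mu\nu}z_\mu/|T_\mu|_p.
\end{equation}
Every character in $\mathcal{E}_p(\widetilde{G},1)$ is a rational linear combination of Deligne--Lusztig characters with $\theta$ of $p$-power order. Hence every $\eta\in\mathcal{I}$ is a rational linear combination of the $R_\mu$ on the $p$-regular elements. Write $\varphi=\sum_\mu b_\mu R_\mu$ in this sense.

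The normal subgroup $K=G\times\pcore_{p'}(\Z(\widetilde{G}))$ has index $p^a$ in $\widetilde{G}$ and contains all $p$-regular elements. The constituents of $\varphi_K$ have vertices of order $|Q|$. Applying Lemma~\ref{facts}(iv) to $K$ and using \eqref{orth}, we get
\[
p^a|Q|\,z_\mu b_\mu/|T_\mu|_p=p^a|Q|\langle R_\mu,\varphi\rangle'\in\mathbb{Z}_{(p)}.
\]
If $\mu\ne(p)$, then $|T_\mu|_p\ge p^{2a}$ and $|z_\mu|_p\le p$, so that $b_\mu\in p\mathbb{Z}_{(p)}$. Since $1=\langle\Phi_\varphi,\varphi\rangle'=\sum_\mu b_\mu\langle\Phi_\varphi,R_\mu\rangle$, it follows that
\begin{equation}\label{cox}
b_{(p)}\notin p\mathbb{Z}_{(p)}.
\end{equation}

Let $\Gamma$ be the Gelfand--Graev character of $\widetilde{G}$. It is projective, and its inner product with every Deligne--Lusztig character is $\pm1$. Hence $\langle\Gamma,\varphi\rangle'=\sum_\mu\pm b_\mu\ne0$. Each $\Phi_\eta$ with $\eta\in\mathcal{I}$ has a nonzero inner product with some $R_\mu$, so it has a unipotent constituent. But the only unipotent constituent of $\Gamma$ is the Steinberg character, which occurs once. Thus $\varphi$ is the only $\eta\in\mathcal{I}$ with $\langle\Gamma,\eta\rangle'\ne0$.

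The torus $T_{(1^p)}\cong C_{q+1}^p$ has a character $\theta$ of order $p$ whose $p$ components are distinct. Then $\chi=\pm R_{T_{(1^p)}}^{\widetilde{G}}(\theta)$ is an irreducible character in $\mathcal{E}_p(\widetilde{G},1)$, and $\langle\Gamma,\chi\rangle=1$. Consequently, $\varphi$ is a modular constituent of $\chi$.

Let $w_0$ be the longest element of $S_p$. For $w\in S_p$, the Deligne--Lusztig variety $Y(w)$ affords the virtual character $\Psi_w:=\Psi_\mu$, where $\mu$ is the cycle type of $ww_0$. The theorem of Bonnaf\'e and Rouquier \cite[Section~8]{BR} (see also \cite[Section~1]{Dudas}) gives the following for any irreducible Brauer character $\eta$: if $\langle\Psi_u,\eta\rangle'=0$ for all $u<w$ in the Bruhat order, then $(-1)^{\ell(w)}\langle\Psi_w,\eta\rangle'\ge0$.

Let $\Omega$ be the set of all $w$ such that $\langle\Psi_w,\eta\rangle'\ne0$ for some modular constituent $\eta$ of $\chi$, and let $w$ be minimal in $\Omega$. Then there is no cancellation among these constituents, so $\langle\Psi_w,\chi\rangle'\ne0$. Since $\chi=\pm R_{(1^p)}$ on $p$-regular elements, \eqref{orth} shows that $w=w_0$. As $w_0$ is the greatest element of the Bruhat order, $\Omega\subseteq\{w_0\}$. In particular, $z_{(p)}b_{(p)}=\langle\Psi_{(p)},\varphi\rangle'=0$. This contradicts \eqref{cox}.
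\end{proof}

In the next two proofs we put $v=|Q|$. If $v=1$, then $D=1$; so we assume $v\ge p$. We call a number \emph{small} if it is at most $(2m)^{v^{c'}}$ for some absolute constant $c'$. Absolute constants and $(3v^4)!$ are small, and a product of at most $3v^4$ uniformly small numbers is small.

\begin{proof}[Proof (of Theorem~\ref{main}).]
The bound \eqref{bound} follows from the second assertion with $m=m_p(G)$, so we prove the latter. Let $S$ be the given simple module. Consider the blocks $C$ of finite groups $H$ such that
\begin{itemize}
\item $C$ has a defect group isomorphic to $D$,
\item there is a Morita equivalence between $B$ and $C$ sending $S$ to a module with a vertex of order at most $|Q|$,
\item every nonabelian simple section of $H$ is involved in $G$.
\end{itemize}
Choose one with $|H:\pcore_{p'}(\Z(H))|$ minimal, and replace $(G,B)$ by it. Put $Z=\pcore_{p'}(\Z(G))$. By the Fong--Reynolds theorem and minimality,
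\begin{enumerate}[(R1)]
\item every block of a normal subgroup of $G$ which is covered by $B$ is $G$-stable.
\end{enumerate}

Let $N\unlhd G$ be such that $Z\le N$ and $B$ covers a nilpotent block of $N$. By \cite{KP} (cf. \cite[Proposition~6.1]{AE}), $B$ is basic Morita equivalent to a block, with defect group isomorphic to $D$, of a group $\widetilde{G}$ of the following form. There are a central $p'$-subgroup $\widetilde{Z}$ and a normal subgroup $M\ge\widetilde{Z}$ with $M/\widetilde{Z}\cong D\cap N$ and $\widetilde{G}/M\cong G/N$. The bimodule giving the equivalence has a diagonal vertex, so by Mackey's formula the equivalence does not increase the orders of vertices. Minimality gives $|G:N||D\cap N|\ge|G:Z|$, that is, $N=(D\cap N)\times Z$. Taking $N=\pcore_{p'}(G)$, we obtain
\begin{enumerate}[(R2)]
\item $\pcore_{p'}(G)=Z$ is central.
\end{enumerate}

Let $L_1,\ldots,L_t$ be the components of $G$, let $K$ be their product, and let $b$ be the block of $K$ covered by $B$. Then $b$ covers a unique block $b_i$ of $L_i$. By Lemma~\ref{facts}(v), $D_i:=D\cap L_i$ is a defect group of $b_i$. Suppose that $D_i$ is central in $L_i$. By (R1) the same holds for all conjugates of $L_i$. Let $N$ be the product of $Z$ and these conjugates. Then $B$ covers a block of $N$ with central defect group, and such a block is nilpotent. So $N=(D\cap N)\times Z$ is solvable, which is absurd. Hence
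\begin{enumerate}[(R3)]
\item $D_i\not\le\Z(L_i)$ for $i=1,\ldots,t$.
\end{enumerate}
If the original block is principal, then (R1)--(R3) already hold for the principal block of $G/\pcore_{p'}(G)$, and we use that block instead.

It remains to show that $|D|$ is small if (R1)--(R3) hold and no $L_i/\Z(L_i)$ is $m$-large. By (R3), the images of the $D_i$ in $K/\Z(K)$ generate a direct product of $t$ nontrivial groups. Hence $t\le3v^4$ by Lemma~\ref{rank}. By Clifford's theorem and Lemma~\ref{facts}(iii), each $b_i$ contains a simple module with a vertex of order at most $v$. So each $|D_i|$ is small, by Proposition~\ref{quasisimple} below. Since $b$ is dominated by $b_1\otimes\cdots\otimes b_t$, we have $|D\cap K|\le\prod_i|D_i|$. By (R2), the generalized Fitting subgroup of $G$ is $F^*=\pcore_p(G)KZ$, and $\lvert\pcore_p(G)\rvert\le v$. Thus $|D\cap F^*|$ is small.

Let $G_1\unlhd G$ consist of the elements which centralize $\pcore_p(G)$ and normalize every $L_i$. Then $|G:G_1|\le v!\,t!$ is small. Put $N_0=G_1\cap F^*$. As $\C_G(F^*)\le F^*$, the group $G_1/N_0$ is a section of $\prod_i\Out(L_i)$. By the classification, it is solvable of derived length at most $3$ (cf. \cite[Theorem~2.5.12]{GLS}). So there is a series $N_0\le N_1\le\cdots\le N_6=G_1$ of normal subgroups of $G$ in which each factor is a $p$-group or a $p'$-group. For a $p'$-factor we have $D\cap N_{j+1}=D\cap N_j$. For a $p$-factor we apply Lemma~\ref{pstep} to a simple summand of $S_{N_{j+1}}$. By (R1) and Lemma~\ref{facts}(iii),(v), this gives
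\[
|D\cap N_{j+1}|\le|D\cap N_j|\,|N_{j+1}:N_j|\le v\,|D\cap N_j|^3.
\]
Hence $|D\cap G_1|$ is small, and so is $|D|$. Finally, we choose $c$ at least as large as the constant $c_0$ in the following proposition, which completes the proof.
\end{proof}

\begin{Proposition}\label{quasisimple}
There is an absolute constant $c_0$ with the following property. Let $G$ be a quasisimple group such that $X=G/\Z(G)$ is not $m$-large. If a block of $G$ with defect group $D$ contains a simple module with vertex $Q$, then $|D|\le(2m)^{|Q|^{c_0}}$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{rank}, it suffices to show that $\exp(D)$ is small. If $D$ is abelian, then $D=Q$; so we assume that $D$ is nonabelian. We may disregard finitely many groups $X$. We do so for the sporadic groups, the Tits group, the groups with an exceptional Schur multiplier, the groups of exceptional type over $\mathbb{F}_2$, and $\PSU_3(3)$.

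Let $X$ be an alternating group, so that $\lvert\Z(G)\rvert\le2$. Then $D\Z(G)/\Z(G)$ is isomorphic to a Sylow $p$-subgroup of $A_{pw}$ for some $w$, by \cite{JK} and \cite{Cabanes}. This group contains an elementary abelian subgroup of rank $w-1$. So $w\le3v^4+1$, and $\exp(D)\le2pw$ is small.

Let $X$ be of Lie type in characteristic $p$. Then $D$ is isomorphic to a Sylow $p$-subgroup of $X$ \cite{Humphreys}. The $p$-ranks in \cite[Theorem~3.3.3]{GLS} show that $\log_p|D|$ is at most an absolute constant times the $p$-rank of $X$. That rank is at most $3v^4$, so $|D|$ is small.

From now on $X$ is of Lie type over $\mathbb{F}_q$ with $p\nmid q$. Then $G$ is a central quotient of $\widehat{G}=\bG^F$, where $\bG$ is simple and simply connected. Let $\widehat{Q}$ and $\widehat{D}$ be a vertex and a defect group for the inflated module, as in Lemma~\ref{facts}(vii). If $X$ is of exceptional type, then the part of $|\widehat{G}|$ prime to $q$ divides a product of at most eight factors $q^d-1$ with $d\le30$. Hence, in that case,
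\begin{equation}\label{order}
|\widehat{G}|_p\le\bigl(30\,|q^{p-1}-1|_p\bigr)^8\quad\text{for odd }p,\qquad|\widehat{G}|_2\le\bigl(30\,|q^2-1|_2\bigr)^8\quad\text{for }p=2.
\end{equation}

\textbf{Case 1.} Let $p$ be odd and $\widehat{G}=\SL_n^\epsilon(q)$. Put $\widetilde{G}=\GL_n^\epsilon(q)$ and $\widetilde{D}=\pcore_p(\N_{\widetilde{G}}(\widehat{D}))$. Since $\widehat{D}$ is radical in $\widehat{G}$, we have $\widetilde{D}\cap\widehat{G}=\widehat{D}$. So $\widetilde{D}$ and $\widehat{D}$ have the same normalizer in $\widetilde{G}$, and $\widetilde{D}$ is radical.

Suppose that $p\nmid\gcd(n,q-\epsilon)$. Then $\widehat{G}\times\pcore_p(\Z(\widetilde{G}))$ is a normal subgroup of $p'$-index in $\widetilde{G}$, so $\widetilde{D}=\widehat{D}\times\pcore_p(\Z(\widetilde{G}))$. As $\widehat{D}\cong D$ and $\lvert\Z(D)\rvert\le v$, Lemmas~\ref{rank} and~\ref{radical} give $\exp(D)\le3pv^5$.

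Suppose that $p\mid\gcd(n,q-\epsilon)$, and let $p^a=|q-\epsilon|_p$. Since $X$ is not $m$-large, either $p^a\le m$ or $X=\PSU_p(q)$. In the latter case Lemma~\ref{unitary} gives $p^a\le p|\widehat{Q}|\le p^2v$. So $p^a$ is small. Both $\widetilde{D}/\widehat{D}$ and the kernel of $\widehat{D}\to D$ are cyclic of order at most $p^a$. Therefore $\lvert\Z(\widetilde{D})\rvert\le p^{2a}v$, and the abelian subgroups of $\widetilde{D}$ have rank at most $3v^4+2$. By Lemma~\ref{radical}, $\exp(\widetilde{D})$ is small.

\textbf{Case 2.} Let $p$ be odd, and let $X$ be symplectic or orthogonal. If $q$ is even, we regard type $B$ as type $C$. Then $\widehat{G}$ maps onto a normal subgroup of $2$-power index in the isometry group $I$ of the natural module, and the kernel is a central $2$-group. Hence $D\cong\widehat{D}$ is isomorphic to a radical $p$-subgroup of $I$. Again $\exp(D)\le3pv^5$ by Lemmas~\ref{rank} and~\ref{radical}.

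\textbf{Case 3.} Let $p$ be odd, and let $X$ be of exceptional type. By \eqref{order}, it suffices to show that $|q^{p-1}-1|_p$ is small. If $p=3$, or if $p=5$ and $X=E_8(q)$, this number is at most $m$ by hypothesis; note that the Suzuki groups are $3'$-groups. In the other cases $p\ge5$. As $D$ is nonabelian, $p$ divides the order of the Weyl group $W$ of $\bG$ (cf. \cite[Theorem~4.10.2]{GLS}). So $\bG$ has type $E_6$, $E_7$ or $E_8$, the prime $p$ is good for $\bG$, and $p\nmid\lvert\Z(\bG)\rvert$. In particular, $\widehat{D}\cong D$.

Let $z\in\Z(\widehat{D})$ have order $p$. The group $\bC=\C_{\bG}(z)$ is connected by Steinberg's theorem, and it is a Levi subgroup since $p$ is good \cite[Proposition~13.16]{CE}. Put $\bT=\Z(\bC)^\circ$. Then $\Z(\bC)=\bT\Z(\bG)$, so $z\in\bT^F$. By Lemma~\ref{facts}(ii),
\[
p\le|\bT^F|_p\le\lvert\Z(\widehat{D})\rvert\le v.
\]
Let $\bT_0$ be an $F$-stable maximal torus of $\bC$, with cocharacter group $Y$. Then $F$ acts on $Y$ as $q\phi$, where $\phi$ is an automorphism of the coroot system. Since $W$ has index at most $2$ in the group of these automorphisms, the $p$-part $\phi_p$ of $\phi$ lies in $W$. We identify $Y/pY$ with $\{x\in\bT_0:x^p=1\}$. The equation $F(z)=z$ shows that $\phi$ stabilizes the line spanned by $z$. Hence $\phi_p$ fixes $z$. So $\phi_p$ is represented by an element of $\bC$, and it acts trivially on $\bT$.

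Thus $\phi$ has $p'$-order on the cocharacter group of $\bT$, and $|\bT^F|$ is a product of cyclotomic values $\Phi_d(q)$ with $p\nmid d$. One of them is divisible by $p$. For this one, $d$ is the order of $q$ modulo $p$, and $|\Phi_d(q)|_p=|q^{p-1}-1|_p$. We conclude that $|q^{p-1}-1|_p\le v$.

\textbf{Case 4.} Let $p=2$, so that $m_2(X)\le m$. The Ree groups ${}^2G_2(q)$ have abelian Sylow $2$-subgroups and do not occur.

If $X=\PSL_2(q)$, then $|q-1|_2\le m$. Since $\widehat{G}\cong\SU_2(q)$, Lemma~\ref{unitary} gives $|q+1|_2\le2|\widehat{Q}|\le4v$. So $|\widehat{G}|_2$ is small.

If $X=\PSU_3(q)$, then $X$ involves $\PSL_2(q)$, so $|q-1|_2\le m$. An involution in $\Z(\widehat{D})$ has centralizer $\GU_2(q)$ in $\widehat{G}$. Hence $|q+1|_2\le\lvert\Z(\widehat{D})\rvert\le v$ by Lemma~\ref{facts}(ii), and again $|\widehat{G}|_2$ is small.

Every other group $X$ involves $\PSL_2(q^2)$, or both $\PSL_3(q)$ and $\PSL_2(q)$. Allowing for $q=3$, we get $|q^2-1|_2\le8m$. For exceptional types we are done by \eqref{order}. So let $X$ be classical, with natural module of dimension $n$. Let $e\ge2$ be a power of $2$ with $4e+2\le n$. Then $X$ involves $\PSL_{2e}(q)$, and hence $\PSL_2(q^e)$. Therefore $4e\le|q^e-1|_2\le m$. This shows that $n\le2m+10$. The order of a $2$-element of $\GL_n(q^2)$ is at most $\max_{d\le n}|q^{2d}-1|_2\le8mn$. Since $\widehat{G}$ maps to $\GL_n(q^2)$ with a kernel of order at most $2$, we conclude that $\exp(\widehat{D})\le16mn$ is small.
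\end{proof}

We finish with the examples needed for Corollary~\ref{criterion}. For $p=2$ they are known (cf. \cite{ErDihedral,ErSemi}). The use of varieties to locate a vertex is modelled on Benson \cite{BensonPrincipal}, and the trace argument comes from Puig's theory of pointed groups.

\begin{Proposition}\label{examples}
In each of the following cases, the principal $p$-block of $G$ contains a simple module with vertex $C_p\times C_p$:
\begin{enumerate}[(i)]
\item $G=\PSL_p(q)$ and $p^2\mid q-1$; here $|G|_p=|q-1|_p^{\,p-1}$;
\item $p=2$, $G=\PSL_3(q)$ and $4\mid q+1$; here $|G|_2=4|q+1|_2$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(i) Let $p^a=|q-1|_p$, and let $\theta$ be a character of $\mathbb{F}_{q^p}^\times$ of order $p^{a+1}$. Since $\theta^q\ne\theta$, it defines a cuspidal character $\chi$ of $\GL_p(q)$ of degree $\prod_{i=1}^{p-1}(q^i-1)$. Let $M$ be the group of matrices with last row $(0,\ldots,0,1)$. By \cite{Gelfand}, $\chi_M$ is irreducible and induced from the unitriangular group, so it has $p$-defect zero. Hence $\chi$ reduces modulo $p$ to a simple module $\widetilde{S}$ which is projective over $M$. The central character of $\chi$ has $p$-power order, so $\widetilde{S}$ is a module for $\PGL_p(q)$. It is projective over the image of the diagonal torus, since this lies in the image of $M$.

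As $\theta^{q-1}$ has order $p$, the character $\chi$ is fixed under multiplication by a linear character of order $p$. So $\widetilde{S}_G$ is not simple. Since $G$ has index $p$ in $\PGL_p(q)$, the module $\widetilde{S}_G$ is a sum of $p$ conjugate simple modules. Let $S$ be one of them. Then $|\dim S|_p=p^{a(p-1)-1}<|G|_p$, so $S$ is not projective. By Chouinard's theorem there is an elementary abelian $p$-subgroup $E\le G$ such that $S_E$ is not projective.

An abelian subgroup of $\SL_p(q)$ of exponent dividing $p^2$ is diagonalizable over $\mathbb{F}_q$, so $S$ is projective over its image. Thus $S$ is projective over every subgroup of order $p$, and the preimage $\widehat{E}$ of $E$ in $\SL_p(q)$ is nonabelian. Being a nonabelian $p$-group of degree $p$, the group $\widehat{E}$ is absolutely irreducible. It follows that $\widehat{E}$ is extraspecial of order $p^3$. Automorphisms of $\widehat{E}$ which are trivial on $E$ are inner, so $\C_G(E)=E\cong C_p\times C_p$.

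Let $V$ be a nonprojective indecomposable summand of $S_E$. Then $V$ has vertex $E$. Its rank variety in $E\otimes k$ is nonzero by Dade's lemma, and it contains no $\mathbb{F}_p$-rational line. By Carlson's connectedness theorem, it is a single line (see \cite[Chapter~5]{Benson} for these results). Let $I$ be the stabilizer of the isomorphism class of $V$ in $\N_G(E)$. Then $I/E\le\GL_2(p)$ fixes this line. An element of order $p$ in $\GL_2(p)$ fixes only one line, and that line is rational. So $p\nmid|I:E|$.

Let $\pi$ be the projection of $\End_{kE}(S)$ onto the simple quotient belonging to $V$. Choose $f\in\End_{kE}(S)$ with $\pi(f)=1$ which maps to zero in all other simple quotients. Since $V$ has vertex $E$, the map $\pi$ annihilates relative traces from proper subgroups of $E$. Mackey's formula gives
\[
\pi(\Tr_E^G(f))=\sum_{g\in\N_G(E)/E}\pi({}^gf)=|I:E|\ne0.
\]
So $\Tr_E^G(f)$ is an automorphism of $S$. By Higman's criterion $S$ is relatively $E$-projective, and thus $E$ is a vertex of $S$. Since $\C_G(E)=E$, the group $\N_G(E)$ has only one block. By the Green correspondence and Brauer's third main theorem, $S$ lies in the principal block.

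(ii) The permutation module on the $q^2+q+1$ points of the projective plane has the form $k\oplus S$, where $S$ is simple \cite{Mortimer}. The trivial source module $S$ lifts to a unipotent character, so it lies in the principal $2$-block \cite[Theorem~21.14]{CE}. Its vertices are the maximal $2$-subgroups with nonzero Brauer quotient, that is, the maximal $2$-subgroups fixing at least two points. These are the Sylow $2$-subgroups of the two-point stabilizers, which are Klein four groups.
\end{proof}

In Corollary~\ref{criterion}, the implication (iii)$\Rightarrow$(i) is \eqref{bound}, the implication (i)$\Rightarrow$(ii) is trivial, and (ii)$\Rightarrow$(iii) is Proposition~\ref{examples}. The examples also show that \eqref{bound} has the right shape. A critical group of level $\lambda$ has order divisible by $\lambda^{p-1}$. So in Proposition~\ref{examples}(i) we have $m_p(G)=|q-1|_p$ and $|D|=m_p(G)^{\sqrt{|Q|}-1}$. Hence the constant $c$ in Theorem~\ref{main} cannot be smaller than $1/2$.

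\end{document}
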